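\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\RZ}{\mathbb{R}/\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\sub}{\subseteq}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ang}[1]{\langle#1\rangle}
\DeclareMathOperator*{\Exp}{\mathbb{E}}
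\DeclareMathOperator{\PR}{PR}
\DeclareMathOperator{\AR}{AR}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\GI}{GI}

\title{Polynomial inverse theorem for the $U^d$ norm\\ in every degree and characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Polynomial Gowers Inverse conjecture for polynomial phases. If $f$ is a polynomial of degree $k$ on $\F_p^n$, classical or not, then $e(f)$ has correlation at least $\norm{e(f)}_{U^d}^{C}$ with a polynomial phase of degree below $d$. There is no restriction on $d$, $k$ or $p$, and $C$ depends on $k$ alone.

The main step shows that the rank of a non-classical polynomial is linear in its analytic rank, which is the optimal form of a qualitative theorem of Tao and Ziegler. It also follows that, in every characteristic, the conjecture for arbitrary bounded functions is equivalent to its weak form, in which the correlating polynomial may have any bounded degree.
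\end{abstract}

\section{Introduction}

Let $\F=\F_p$ be a prime field. For $f\colon\F^n\to\RZ$ put $\Delta_vf(x)=f(x+v)-f(x)$, and let $\Delta^df$ be the function $(x,v_1,\ldots,v_d)\mapsto\Delta_{v_1}\cdots\Delta_{v_d}f(x)$. We call $f$ a \emph{polynomial of degree below $d$} if $\Delta^df=0$. This includes the classical polynomials, whose values lie in $\frac1p\mathbb{Z}/\mathbb{Z}\cong\F$. In degrees below $p$ there are no others, up to additive constants; from degree $p$ on there are also \emph{non-classical} ones. With $e(y)=e^{2\pi iy}$, write
\[\bias(f)=|\Exp_xe(f(x))|\quad\text{and}\quad\cor_{<d}(f)=\max_{\deg Q<d}\bias(f-Q).\]
The Gowers norm satisfies $\norm{e(f)}_{U^d}^{2^d}=\bias(\Delta^df)$. For $F\colon\F^n\to\mathbb{C}$ we also write $\norm{F}_{u^d}=\max_{\deg Q<d}|\Exp_xF(x)e(-Q(x))|$, which is at most $\norm{F}_{U^d}$.

The inverse theorem of Bergelson, Tao and Ziegler~\cite{BTZ10,TZ10,TZ12} bounds $\norm{F}_{u^d}$ from below in terms of $\norm{F}_{U^d}$ when $|F|\le1$. The \emph{Polynomial Gowers Inverse conjecture} asks for the bound $\norm{F}_{u^d}\ge(\norm{F}_{U^d}/2)^{O_{d,p}(1)}$. It was proved for $d=3$ by Gowers, Green, Manners and Tao~\cite{GGMT}, and very recently for $d=4$ by Green and Peluse~\cite{GP26}. For larger $d$, Mili\'cevi\'c~\cite{Mil26} obtained a quasi-polynomial bound when $p\ge d$. Low characteristic is much less understood; see~\cite{Mil22} for $U^5$ and $U^6$ over $\F_2$.

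\subsection{Gowers inverse in bounded degree}

Following Milo and Moshkovitz~\cite{MM26}, let $\GI_d(k)$ be the inverse problem for $F=e(f)$ with $\deg f\le k$. For $p>k$ it was solved qualitatively by Green and Tao~\cite{GT09}. In the same range of $p$, Mili\'cevi\'c and Randelovi\'c~\cite{MR25} proved a polynomial bound for $\GI_d(d)$. Milo and Moshkovitz proved nearly polynomial bounds for $\GI_d(d+1)$, and for homogeneous $f$ of degree below $2d$. We obtain a polynomial bound in all cases.

\begin{main}\label{thm:main}
For every $k$ there is $C_k$ such that, for every prime $p$, every $d\ge1$ and every polynomial $f\colon\F_p^n\to\RZ$ of degree at most $k$,
\[\cor_{<d}(f)\ge\bias(\Delta^df)^{C_k}.\]
\end{main}

The exponent is independent of $p$, so the theorem is new for $d=3,4$ as well when the field is large. The proof also applies to averages of polynomial phases, such as the indicator of a variety cut out by any number of equations of degree at most $k$ (Remark~\ref{rem:more}).

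Most of the work lies in the range $p\le k$, and in particular over $\F_2$. There one cannot recover a polynomial from its top derivative by dividing by $k!$. Non-classical polynomials are then unavoidable even for classical $f$, as the elementary symmetric polynomial $S_4$ over $\F_2$ shows~\cite{GT09,LMS11}. The main technical result of Tao and Ziegler~\cite[Theorem~1.20]{TZ12} says that a polynomial of degree $k$ with large $U^k$ norm is a function of boundedly many polynomials of lower degree. Their proof gives no bound. Polynomial bounds for classical polynomials of degree $k=p$ were found by Lampert~\cite{Lam23}. We prove a linear bound in general.

\begin{main}\label{thm:rank}
Let $k\ge2$, let $p$ be any prime, and let $f\colon\F_p^n\to\RZ$ have degree at most $k$, with $\bias(\Delta^kf)=p^{-r}$. Then
\[f=\Phi(Q_1,\ldots,Q_s)+Q_0\quad\text{with}\quad s=O_k(r),\]
for some function $\Phi$ and polynomials $Q_0,\ldots,Q_s$ of degree below $k$.
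\end{main}

This is optimal up to the constant, since any such representation forces $r=O_k(s)$.

We do not prove the conjecture for arbitrary functions. However, Tao and Ziegler reach their inverse theorem in two stages: they first find a correlating polynomial of some bounded degree, and then lower its degree. We show that the second stage costs only a power.

\begin{main}\label{thm:weak}
Fix $p$ and $d$. Suppose there are $k$ and $C$ such that $\norm{F}_{u^{k+1}}\ge(\norm{F}_{U^d}/2)^C$ for all $n$ and all $F\colon\F_p^n\to\mathbb{C}$ with $|F|\le1$. Then the Polynomial Gowers Inverse conjecture holds for $U^d$ over $\F_p$.
\end{main}

\section{Preliminaries and proof outline}

\subsection{Preliminaries}

Let $\K$ be the algebraic closure of $\F$. Implied constants depend only on $k$. In Theorem~\ref{thm:DR} and Sections~\ref{sec:rel}--\ref{sec:final} they may also depend on $p$; this is harmless, as those results are used only for $p\le k$.

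For a $k$-linear form $T$ over $\F$ with $k\ge2$, the \emph{analytic rank} is
\[\AR(T)=-\log_p\bias(T)=-\log_p\mathbb{P}\big(T(x_1,\ldots,x_{k-1},\cdot)=0\big).\]
It is subadditive~\cite{Lov19}. The \emph{partition rank} $\PR(T)$ is the least number of products of two multilinear forms, on complementary nonempty sets of variables, that add up to $T$.

\begin{theorem}[Chen and Ye~\cite{CY26}]\label{thm:CY}
Every $k$-linear form $T$ over a finite field, $k\ge2$, satisfies $\AR(T)\le\PR(T)=O_k(\AR(T))$.
\end{theorem}

In particular $\AR(T)=\Omega(1)$ if $T\ne0$. If $\deg f\le k$, then $\bar f=\Delta^kf$ does not depend on $x$ and is a symmetric $k$-linear form over $\F$, the \emph{polarization} of $f$. The values of $f$ lie in a coset of $p^{-k}\mathbb{Z}/\mathbb{Z}$~\cite{TZ12}. Hence Fourier expansion of $e(\Phi)$ gives, for $Q_i$ of degree below $k$,
\begin{equation}\label{eq:fourier}
e\big(\Phi(Q_1,\ldots,Q_s)+Q_0\big)=\sum_{\deg Q<k}c_Qe(Q)\quad\text{with}\quad\sum|c_Q|\le p^{ks}.
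\end{equation}
So the left side has $u^k$ norm, and thus $U^k$ norm, at least $p^{-ks}$.

\paragraph{Multilinear ideals.}
Fix finite-dimensional spaces $V_1,\ldots,V_k$ with vector variables $x_1,\ldots,x_k$; we call the indices \emph{slots}. Let $R_I$ be the space of multilinear forms in $x_I=(x_i)_{i\in I}$. Then $R=\bigoplus_{I\sub[k]}R_I$ is a ring, namely the polynomial ring modulo the non-multilinear monomials.

A \emph{system} is a finite list $\bg$ of elements $g_i\in R_{I_i}$, each with a specified \emph{support} $I_i\ne\emptyset$. We write $\ang\bg$ for its ideal, and $\bg_B$ for the members with support inside $B$. For a subspace $\fa\sub R_I$, let $\PR(\fa)$ be the least size of a system, with supports strictly inside $I$, whose ideal contains $\fa$. For the span of one form this is its partition rank.

\paragraph{Symmetric forms.}
Let $\Gamma(V)$ be the direct sum over $a\ge 0$ of the spaces of symmetric $a$-linear forms on $V$. A \emph{placement} of such a form $u$ is $u(x_I)$ with $|I|=a$. Define
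\[uv=\sum_{(I,J)}u(x_I)v(x_J),\qquad\gamma_m(u)=\sum_{\{I_1,\ldots,I_m\}}u(x_{I_1})\cdots u(x_{I_m}),\]
summing over ordered, respectively unordered, partitions of the slots into blocks of the right sizes. This makes $\Gamma(V)$ the free divided power algebra on $V^*$. It has the basis $\prod_i\gamma_{m_i}(\ell_i)$, for any basis $(\ell_i)$ of $V^*$, and
\begin{equation}\label{eq:pd}
\begin{gathered}
u^m=m!\,\gamma_m(u),\qquad\gamma_m(u+v)=\sum_a\gamma_a(u)\gamma_{m-a}(v),\\
\gamma_m(uv)=\gamma_m(u)v^m,\qquad\gamma_a(\gamma_b(u))\in\mathbb{Z}\gamma_{ab}(u).
\end{gathered}
\end{equation}

We also use partially symmetric forms, that is, elements of $\Gamma(V)\otimes R_B$ for a set $B$ of further slots that are never permuted. A homogeneous element has a \emph{type} $(a,I)$ with $I\sub B$, and degree $a+|I|$. If $I\ne\emptyset$, its divided powers $\gamma_m$ vanish for $m\ge2$. For a list $\bu$ of homogeneous elements of positive degree, $[\bu]$ denotes the ideal generated by all $\gamma_m(u)$ with $u\in\bu$ and $m\ge1$.

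\begin{definition}[divided rank]
For a space $\fa$ of partially symmetric forms of one type, $\DR(\fa)$ is the least size of a list $\bu$ of elements of lower degree with $\fa\sub[\bu]$.
\end{definition}

Members of $\bu$ whose type does not fit inside that of $\fa$ can be dropped. Listing all placements shows $\PR=O(\DR)$. Our main algebraic result is the converse.

\begin{theorem}\label{thm:DR}
Every symmetric $k$-linear form $T$ over $\F_p$, $k\ge2$, has $\DR(T)=O(\PR(T))$.
\end{theorem}

Divided powers appear for the same reason as the symmetric powers of forms in~\cite{TZ12}: over $\F_2$, the polarization of $S_4$ is $\gamma_2(\bar S_2)$.

\subsection{Proof outline}

Theorem~\ref{thm:main} follows from Theorem~\ref{thm:rank} by a dichotomy. A phase of degree at least $d$ is either negligible in the $U^d$ norm, or is a combination of polynomially many phases of lower degree. We apply this to each phase separately, so no family of polynomials is ever regularized.

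Theorem~\ref{thm:DR} is first proved over $\K$. Section~\ref{sec:rel} shows that any $r$ multilinear forms can be rewritten in terms of $O(r)$ others so that all their relations become trivial. The argument expands at a generic point, as in the work of Cohen and Moshkovitz~\cite{CM23} and Moshkovitz and Zhu~\cite{MZ22}. It follows that the leading term of a decomposition of a symmetric form is symmetric. Section~\ref{sec:closed} peels off such terms one at a time.

Over $\F$ there may be no generic point, and Section~\ref{sec:descent} gets around this by working with many copies of $T$. Algebraic curves turn a decomposition over $\K$ into $O(Lr)$ generators over $\F$ that serve $L$ copies at once. We must then divide these shared generators among the copies. For linear generators this is linear algebra. Generators of higher degree are treated as new variables, which lowers the degree and allows an induction.

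Finally, Section~\ref{sec:final} lifts products and divided powers of forms to functions of non-classical polynomials.

\section{Degree lowering and the high characteristic case}\label{sec:lower}

For $p>k$, Theorem~\ref{thm:rank} is a standard consequence of Theorem~\ref{thm:CY}. Indeed, $f$ differs from the classical polynomial $\bar f(x,\ldots,x)/k!$ by a polynomial of degree below $k$, and one restricts a partition rank decomposition of $\bar f$ to the diagonal. In this section we deduce Theorems~\ref{thm:main} and~\ref{thm:weak} from Theorem~\ref{thm:rank}, for any $p$. We may assume $d\le k$.

\begin{lemma}[decomposition]\label{lem:dec}
Let $d\ge2$, $0<\varepsilon<1$ and $\deg f\le k$. Then $e(f)=\sum_{\deg Q<d}c_Qe(Q)+Z$, with $\sum|c_Q|\le\varepsilon^{-O(1)}$ and $\norm{Z}_{U^d}\le\varepsilon$.
\end{lemma}
\begin{proof}
Induct on $j=\deg f$. There is nothing to prove if $j<d$ or $\norm{e(f)}_{U^d}\le\varepsilon$. Otherwise $\norm{e(f)}_{U^j}>\varepsilon$, by monotonicity of the Gowers norms. By Theorem~\ref{thm:rank} and~\eqref{eq:fourier}, $e(f)$ is then a combination of phases of degree below $j$ whose coefficients have total modulus at most $\varepsilon^{-C}$. Apply the induction hypothesis to each of them with $\varepsilon^{C+1}$.
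\end{proof}

For $|F|\le1$, let $\DD F$ be the dual function: $\ang{G,\DD F}$ is the $U^d$ inner product with $G$ at one vertex of the cube and $F$ at all the others. Then $|\DD F|\le1$ and $\ang{F,\DD F}=\norm{F}_{U^d}^{2^d}$. The Cauchy--Schwarz--Gowers inequality, applied in $d$ or in $d-1$ directions, gives
\begin{equation}\label{eq:csg}
|\ang{G,\DD F}|\le\norm{G}_{U^d}\quad\text{and}\quad|\ang{G,\DD F}|\le\Exp_h\norm{G\cdot\overline{F(\cdot+h)}}_{U^{d-1}}.
\end{equation}
Call $G$ an \emph{$M$-combination} if $G=\sum c_ie(f_i)$ with $\deg f_i\le k$ and $\sum|c_i|\le M$.

\begin{lemma}\label{lem:step}
Let $d\ge2$, $M\ge1\ge\eta>0$ and $|F|\le1$. If $|\ang{G,\DD F}|\ge\eta$ for an $M$-combination $G$, then $\norm{Fe(-Q)}_{U^{d-1}}\ge(\eta/2M)^{O(1)}$ for some $Q$ of degree below $d$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:dec} to each $f_i$ with $\varepsilon=\eta/2M$. By~\eqref{eq:csg} the errors contribute at most $\eta/2$. So $|\ang{e(Q),\DD F}|\ge(\eta/2M)^{O(1)}$ for some $Q$ of degree below $d$. By the second part of~\eqref{eq:csg}, a translate of $Q$ is as required.
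\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We claim that every $M$-combination $F$ with $|F|\le1\le M$ satisfies
\begin{equation}\label{eq:comb}
\norm{F}_{u^d}\ge(\norm{F}_{U^d}/2M)^{O(1)}.
\end{equation}
For $d=1$ the two norms agree. For $d\ge2$, apply Lemma~\ref{lem:step} with $G=F$, and then the induction hypothesis to the $M$-combination $Fe(-Q)$.

Now take $F=e(f)$ and $M=1$. We may assume $j=\deg f\ge d\ge2$. Since $\Delta^jf$ is a nonzero multilinear form, $\norm{F}_{U^d}\le\norm{F}_{U^j}\le1-\Omega(1)$. So the factor $2$ can be absorbed into the exponent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
Let $d\ge2$ and $\delta=\norm{F}_{U^d}>0$. Put $\varepsilon=\delta^{2^{d+1}}/2$ and $M=(2/\varepsilon)^C$. We claim that $\norm{\DD F-G}_1\le\varepsilon$ for some $M$-combination $G$; this use of duality follows~\cite{GW11}. If not, the separation theorem gives $H$ with $\norm{H}_\infty=1$ and
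\[1\ge|\ang{H,\DD F}|>\varepsilon+M\norm{H}_{u^{k+1}}.\]
Then $\norm{H}_{U^d}>\varepsilon$ by~\eqref{eq:csg}, so $M\norm{H}_{u^{k+1}}\ge1$, a contradiction.

As $\norm{\DD F}_2\ge\delta^{2^d}$, we get $|\ang{G,\DD F}|\ge\norm{\DD F}_2^2-\varepsilon\ge\varepsilon$, and Lemma~\ref{lem:step} applies. The hypothesis for $d$ implies the hypothesis for $d-1$, so induction on $d$ finishes the proof.
\end{proof}

\begin{remark}\label{rem:more}
The indicator of the zero set of classical polynomials $f_i$ of degree at most $k$ is the $1$-combination $\Exp_ce(\sum c_if_i)$, so~\eqref{eq:comb} applies to it. Also, over any finite field $\F_q$ of characteristic above $k$, the arguments of this section work with polynomials over $\F_q$ throughout. Thus Theorem~\ref{thm:main} also holds in the setting of~\cite{MM26}.
\end{remark}

\section{Relations among multilinear forms}\label{sec:rel}

In this section and the next we work over $\K$.

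\begin{lemma}[smooth point]\label{lem:point}
Consider a system on $V_0\times\cdots\times V_k$ with no member of support $\{0\}$. Let $Z_i\sub V_0\times\cdots\times V_i$ be the scheme defined by the members supported in $\{0,\ldots,i\}$. There is a point of $Z_k$ at which every projection $Z_k\to Z_i$ is smooth, and whose image in every $Z_i$ is a smooth point.
\end{lemma}
\begin{proof}
Start with $Z_0=V_0$. Suppose we have a nonempty smooth open subset of $Z_{i-1}$. The new equations are linear in $x_i$, with a matrix depending on $x_0,\ldots,x_{i-1}$. Shrink the subset to the locus where this matrix has maximal rank. Over that locus $Z_i$ is a vector bundle, which we take as the next subset. Any point of the last subset works.
\end{proof}

We will often take $V_0=0$ and order the slots so that a given set $B$ comes first. Call the point $w$, put $x=w+y$, and regard polynomials as elements of $\PP=\K[[y]]$. The lemma then gives:
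\begin{itemize}
\item[(S)] The ideal of $\bg$ in $\PP$ is generated by a sublist $f=(f^B,f')$ with independent differentials at $w$. Here $f^B\sub\bg_B$ generates the ideal of $\bg_B$, and the differentials of $f'$ in the variables outside $B$ are independent.
\end{itemize}
For $a\in\PP$, let $a_I\in R_I$ be its \emph{component} that is multilinear in $y_I$ and free of the other variables. The map $a\mapsto\sum_Ia_I$ is a ring homomorphism $\PP\to R$. For $g\in R_I$, the components of $g(w+y)$ are indexed by subsets of $I$, and the $I$-component is $g$.

\subsection{Making relations trivial}

Attach to each $g_i$ a variable $z_i$ with the same support. In $R[z]$ we again discard monomials with overlapping supports. A \emph{syzygy} is a linear form $\sum h_iz_i$ with $\sum h_ig_i=0$. It is \emph{trivial} if it is an $R$-combination of the syzygies $g_iz_l-g_lz_i$.

A \emph{refinement} of $\bg$ is a system $\bg'$ together with homogeneous identities $g_i=\sum_lM_{il}g'_l$. It acts by $z_i\mapsto\sum_lM_{il}z'_l$, taking syzygies to syzygies and trivial ones to trivial ones. Refinements can be composed.

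\begin{proposition}\label{prop:syz}
Every system of size $r$ has a refinement of size $O(r)$ that makes all its syzygies trivial.
\end{proposition}
\begin{proof}
Induct on $k$. By composing refinements, we may treat the syzygies of each support $I$ separately. If $I\ne[k]$, apply the induction hypothesis to $\bg_I$.

So let $I=[k]$. Among the members of support $[k]$, keep only a basis modulo the ideal of the other members. After this refinement they occur in no syzygy, so we may assume that all $I_i\ne[k]$. This also settles $k=1$.

Let $V_0$ be the space of syzygies $h=(h_i)$ of support $[k]$. Apply Lemma~\ref{lem:point} to the equations $g_i(x)$ and $h_i(x)$, which are multilinear in $(h,x)$. We get a point $(h^0,w)$ at which the projection to $V_0$ is smooth. Hence for every $h\in V_0$ there is a direction $v$ with
\[\partial_vg_i(w)=0\quad\text{and}\quad\partial_vh_i^0(w)=h_i(w)\quad\text{for all }i.\]
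Let $G=(\bg,h^0)$, a system of size $2r$. Differentiating $\sum g_ih_i^0=0$ shows that
\[a=(h-\partial_vh^0,\ -\partial_v\bg)\]
satisfies $\sum a_iG_i=0$. All entries of $a$ vanish at $w$.

The fiber over $h^0$ is smooth at $w$. So in $\PP$ we have $G_i=\sum_{l\in C}M_{il}G_l$, where the $G_l$ with $l\in C$ have independent differentials. With formal variables $\zeta_i$, write
\begin{equation}\label{eq:split}
\sum_ia_i\zeta_i=\sum_ia_i\Big(\zeta_i-\sum_{l\in C}M_{il}\zeta_l\Big)+\sum_{l\in C}\Big(\sum_ia_iM_{il}\Big)\zeta_l.
\end{equation}
The last sum is a relation among a regular sequence, so it is a $\PP$-combination of the relations $G_l\zeta_{l'}-G_{l'}\zeta_l$.

Let $\bg'$ consist of the components $G_i(w+y)_J$, for nonempty $J$ inside the support of $G_i$. It has size $O(r)$ and contains $\bg$. Map~\eqref{eq:split} to $R[z']$ by $\zeta_i\mapsto\sum_Jz'_{i,J}$, and take the part of support $[k]$. The left side becomes $\sum h_iz_i$, because the terms involving $\partial_v$ have too low a degree. The last sum becomes a trivial syzygy. Since the $a_i$ have no constant term, the middle sum becomes an $R$-combination of syzygies of $\bg'$ with supports other than $[k]$. A further refinement, independent of $h$, makes all of these trivial.
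\end{proof}

\subsection{Leading terms}

A \emph{pattern} $\pi$ is a set of $m\ge1$ disjoint nonempty \emph{blocks} $I_1,\ldots,I_m\sub[k]$. We write $I_0$ for the set of remaining slots. The \emph{level} of $\pi$ is $(m,\omega)$, where $\omega=k-|I_0|$. A level $(m',\omega')$ is \emph{deeper} than $(m,\omega)$ if $m'>m$, or if $m'=m$ and $\omega'<\omega$. There are at most $k^2$ levels.

An \emph{expansion} over $\bg$ is a family $X$ of tensors
\[X_\pi\in R_{I_1}\otimes\cdots\otimes R_{I_m}\otimes R_{I_0}\]
whose factor at each block lies in the span of the members of $\bg$ with that support. Its \emph{value} is $\sum_\pi X_\pi$, multiplied out in $R_{[k]}$.

\begin{lemma}[leading terms]\label{lem:lead}
For every system $\bg$ of size $r$ and every $B\sub[k]$, there is a system $\bg'$ of size $O(r)$ with the following property. Let $D_I\sub R_I$ consist of the elements of the ideal generated by the members of $\bg'$ with support strictly inside $I$.

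Let $X$ be an expansion over $\bg$ whose patterns have level $\tau$ or deeper and no block inside $B$. Suppose its value is congruent modulo $\ang{\bg_B}$ to $\sum_{i=1}^su_iv_i$, with homogeneous $u_i,v_i\in\ang\bg$. Then for each $\pi$ of level $\tau$, the image of $X_\pi$ in
\begin{equation}\label{eq:quot}
(R_{I_1}/D_{I_1})\otimes\cdots\otimes(R_{I_m}/D_{I_m})\otimes(R/\ang{\bg'})_{I_0}
\end{equation}
is a sum of $O(s)$ products. In each product, the blocks and the slots of $I_0$ are divided between two factors, and each factor receives at least one block. In particular, the image is zero if $s=0$.
\end{lemma}

The property persists if $\bg'$ is enlarged.

\begin{proof}
Take $w$ and $f$ from (S), and write $g_i=\sum_lM_{il}f_l$ in $\PP$. Let $\bg^1$ be the system of components $g_i(w+y)_J$, with variables $z_{i,J}$. Put $Z_i=\sum_Jz_{i,J}$, and write $Z_{f_l}$ for the $Z_i$ with $g_i=f_l$. Then $Z_i-\sum_lM_{il}Z_{f_l}$ is a syzygy of $\bg^1$. Let $\bg'$ be the refinement of $\bg^1$ given by Proposition~\ref{prop:syz}. Trivial syzygies have coefficients in $\ang{\bg'}$, so after refining,
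\begin{equation}\label{eq:Z}
Z_i\equiv\sum_lM_{il}Z_{f_l}\pmod{\ang{\bg'}}.
\end{equation}

Let $\tau=(m,\omega)$. Represent $X$ by a polynomial in $R[z]$, and let $X_m$ be its part of degree $m$ in $z$. Complete $f$ to a system of formal coordinates on $\PP$. In the assumed congruence, set $f^B=0$ and compare the terms of degree $m$ in $f'$. This gives a congruence in $\PP[\zeta]$, modulo $f$ and the variables $\zeta^B$ corresponding to $f^B$:
\[X_m(M\zeta)\equiv\sum_{i=1}^s\sum_{a=1}^{m-1}U_{i,a}(\zeta)V_{i,m-a}(\zeta).\]
Here $U_{i,a}$ and $V_{i,a}$ are homogeneous of degree $a$ in $\zeta$.

Substitute $\zeta_l\mapsto Z_{f_l}$, pass from $\PP$ to $R$, and refine. By~\eqref{eq:Z} the left side becomes $X_m(Z)$, with coefficients expanded at $w$. Its part of support $[k]$ is the original $X_m$. So the refinement of $X_m$ is a sum of $O(s)$ products of two polynomials of positive degree in $z'$, modulo $\ang{\bg'}$ and the variables supported in $B$.

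Now extract the monomials whose variables have supports $I_1,\ldots,I_m$. These contain no variable supported in $B$. Refinement can only shrink blocks, and $\omega$ is maximal in $X_m$, so only $X_\pi$ contributes. Replacing each $z'_l$ by $g'_l$ modulo $D_{I_t}$, where $I_t$ is its support, yields the image of $X_\pi$ in~\eqref{eq:quot}.
\end{proof}

The last lemma of this section divides a shared decomposition among forms in independent variables.

\begin{lemma}[separation]\label{lem:sep}
Suppose that the space in each slot outside $B$ is a direct sum $\bigoplus_aU_a$, and that in these slots $X_a\in R_{[k]}$ depends only on the summand $U_a$. Let $\bg$ be a system of size $r$ with $X_a\in\ang{\bg_B}+\ang\bg^2$ for all $a$. Then there is a system $\bb$ of size $O(r)$, supported in $B$, such that each $X_a$ is congruent modulo $\ang\bb$ to a form of partition rank $r_a$ in the same variables, with $\sum r_a=O(r)$.
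\end{lemma}
\begin{proof}
Take $w$ and $f$ from (S), and use coordinates adapted to the direct sums. Choose a set $C$ of $|f'|$ coordinates outside $B$ in which the Jacobian of $f'$ is invertible. Let $C_a$ be those belonging to $U_a$.

Fix $a$. Some $|C\setminus C_a|$ members of $f'$ have invertible Jacobian in $C\setminus C_a$. In the summands other than $U_a$, set the $y$-coordinates outside $C$ to zero. Then solve these equations for $C\setminus C_a$ by the formal implicit function theorem. This substitution changes neither $X_a(w+y)$ nor $f^B$. So modulo $f^B$, the series $X_a(w+y)$ is a sum of $|C_a|$ products of two series without constant term. Take $[k]$-components, and let $\bb$ consist of the components of $f^B$.
\end{proof}

\section{Divided rank over the algebraic closure}\label{sec:closed}

Let $\A=\Gamma(V)\otimes R_B$, with symmetric slots $[j]$ and $B=[k]\setminus[j]$. We first translate between divided powers and expansions. This part is valid over any field.

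Let $E\sub\A$ be a finite-dimensional graded space of \emph{generators}, of positive degrees. A \emph{monomial} is a formal product $\gamma_{m_1}(g_1)\cdots\gamma_{m_t}(g_t)\,h$ of total type $(j,B)$, with homogeneous $g_i\in E$ and a \emph{coefficient} $h\in\A$. Its level is $(\sum m_i,\sum m_i\deg g_i)$. An \emph{expression} is a sum of monomials, regarded as an element of $\Gamma(E^*)\otimes\A$. It has a value in $\A$.

Writing out all placements turns an expression into an expansion with the same value and levels. Fix homogeneous bases of $E$ and $\A$. The group $\mathfrak S_j$ permutes the resulting basis tensors, and the basic monomials correspond exactly to the orbit sums. Thus \emph{expressions are the same as $\mathfrak S_j$-invariant expansions whose factors are placements of elements of $E$ at the blocks, and of $\A$ at $I_0$.}

\begin{lemma}\label{lem:push}
Suppose that the coefficient of a monomial lies in $[\bu]$, or that one of its generators $g$ lies in $[\bu]$ and all members of $\bu$ have degree below $\deg g$. Then its value is the value of a sum of deeper monomials in $E$ and $\bu$.
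\end{lemma}
\begin{proof}
In the first case the number of factors increases. In the second, \eqref{eq:pd} writes $\gamma_a(g)$ as a sum of multiples of products $\prod_t\gamma_{a_tb_t}(u_t)$, with $\sum a_t=a$ and $b_t\ge1$. Either $\sum a_tb_t>a$, or the product has degree $\sum a_t\deg u_t<a\deg g$.
\end{proof}

\begin{proposition}\label{prop:closed}
Over $\K$, every space $\fa\sub\A$ of forms of type $(j,B)$ has $\DR(\fa)=O(\PR(\fa))$.
\end{proposition}
\begin{proof}
Put $r=\PR(\fa)$. We induct on $k$, and for fixed $k$ on $j$. For $j\le1$ the two ranks coincide.

Let $j\ge2$, and let $\A'=\Gamma(V)\otimes R_{B\cup\{j\}}$ be the algebra in which slot $j$ is no longer permuted. By induction there are $O(r)$ homogeneous $g\in\A'$, of degrees below $k$, with
\[T=\sum_gg\,h_g^T\qquad(T\in\fa),\]
where $h_g^T\in\A'$ is linear in $T$. Here higher divided powers are listed as further generators; they avoid slot $j$, so their degree is below $k$.

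Call a homogeneous element of $\A'$ \emph{outer} if it occupies none of the $j$ slots outside $B$, \emph{full} if it occupies all of them, and \emph{mixed} otherwise. We will subtract from each $T$, a bounded number of times, an element of an ideal $[\bu]\sub\A$ with $O(r)$ generators of degree below $k$. Each time we replace $\fa$ by the span of the remainders.

\medskip\noindent\emph{Step 1: removing the full generators.}
If $g$ is full, then $h_g^T$ is outer and of positive degree. Apply Lemma~\ref{lem:point} with $V_0=\fa$ and the slots of $B$, to the equations $g$ (for outer $g$) and $h_g^T$ (for full $g$). We get a point $(T^0,w)$. Write $h_g^0=h_g^{T^0}$, and let $G$ be the list of these equations at $T=T^0$, expanded at $w$.

The projection to $\fa$ is smooth, so the constant vector field $T$ lifts. This gives a derivation $\xi=\sum_e\xi_e\partial_e$ in the coordinates of $B$, with power series coefficients, such that modulo $G$
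\[\xi g\equiv0\quad(g\text{ outer}),\qquad\xi h_g^0\equiv h_g^T\quad(g\text{ full}).\]
The Jacobian of $G$ has constant rank on the smooth fiber near $w$, so its image modulo $G$ is generated by at most $|G|$ columns. Hence the same $O(r)$ coordinates $e$ suffice for all $T$.

By the product rule, $T\equiv\xi T^0=\sum_e\xi_e\partial_eT^0$ modulo $G$ and all $g,h_g^0$ with $g$ mixed. Take $B$-components. The components of $\partial_eT^0(w+y)$ lie in $\A$ and have degree below $k$, and those of $\xi_e$ lie in $R_B$ or a smaller $R_I$, so we may subtract their contribution. The components of $G$ are outer, and those of a mixed $g$ or $h_g^0$ are mixed. We may therefore assume that there are no full generators.

\medskip\noindent\emph{Step 2: removing one level.}
Suppose that, modulo the outer generators, each $T$ is the value of an expression $X$ over $\A'$ in $O(r)$ mixed generators, with monomials of level $\tau$ or deeper. Apply Lemma~\ref{lem:lead} to $B$ and the system of all $\mathfrak S_j$-translates of placements of the generators. Enlarge $\bg'$ so that it is $\mathfrak S_j$-stable.

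For $\sigma\in\mathfrak S_j$, the value of $X-\sigma X$ vanishes modulo the outer generators. So the image $\bar X$ in~\eqref{eq:quot} of the level-$\tau$ part $X_\tau$ is $\mathfrak S_j$-invariant.

Let $E^0$ be the span of the mixed generators that avoid slot $j$. These are elements of $\A$. Let $\pi$ be a pattern occurring in $X_\tau$, and let $I$ be one of $I_0,\ldots,I_m$. Since the blocks are mixed, $I\not\supseteq[j]$, so $j\notin\sigma I$ for some $\sigma\in\mathfrak S_j$. The factor of $X_{\sigma\pi}$ at $\sigma I$ lies in the placement of $E^0$, or of $\A$ if $I=I_0$. By invariance, the factor of $\bar X_\pi$ at $I$ lies in the image of the corresponding placement. As this holds for each $I$, the tensor $\bar X_\pi$ lies in the tensor product of these images.

The kernels of the quotient maps in~\eqref{eq:quot}, on $E^0$ and on $\A$, do not depend on the placement. Choose graded complements to them. Then $\bar X$ has a unique lift $Y$ with factors in these complements, and $Y$ is $\mathfrak S_j$-invariant. So $Y$ is an expression over $\A$, with value in $[E^0]$. We subtract this value from $T$.

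Now $X_\tau-Y$ is an expression over $\A'$, in $O(r)$ mixed generators, whose image in~\eqref{eq:quot} is zero. Use bases that contain bases of the kernels. Then each of its monomials has a generator in some $D_I$, or a coefficient in $\ang{\bg'}$.
\begin{itemize}
\item The generators of a given type that lie in $D_I$ form a space with $\PR=O(r)$. By induction on $k$, it has $\DR=O(r)$.
\item The coefficients of a given type that lie in $\ang{\bg'}$ form a space which has a subspace of codimension $O(r)$ with $\PR=O(r)$. By induction on $k$, the whole space lies in an ideal $[\bu]$ with $|\bu|=O(r)$.
\end{itemize}
The new generators are mixed or outer, and are independent of $T$. By Lemma~\ref{lem:push}, the remainders have expressions deeper than $\tau$.

\medskip
After the last level, $\fa$ lies in the ideal of $O(r)$ outer forms. That is, $\fa\sub R_{[j]}\otimes J$, where $J$ is the part of that ideal in $R_B$. Since $\fa$ is symmetric in $[j]$, it lies in $\Gamma(V)\otimes J$, and we are done.
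\end{proof}

\section{Descent to the prime field}\label{sec:descent}

The $L$ \emph{copies} of a form on $W$ are its pullbacks to $W^L$ under the $L$ projections.

\subsection{Interpolation}

The first lemma uses a reverse multiplication-friendly embedding~\cite{CCXY18}. Such constructions were used in~\cite{CY24,MZ24} to compare analytic ranks under field extension.

\begin{lemma}\label{lem:curve}
Let $\fa$ be a space of symmetric forms of one degree $d\le k$ on $W$, defined over $\F$. Suppose that $\fa\sub[\bu]$ over $\K$. Then for some $L$, all $L$ copies of $\fa$ lie in $[\bu']$, where $\bu'$ is a list of $O(L|\bu|)$ symmetric forms over $\F$ whose degrees occur in $\bu$.
\end{lemma}
\begin{proof}
Let $\bu$ be defined over $\F_{p^{m_0}}$. By Serre~\cite{Ser83}, there is $c>0$ such that curves over $\F$ of arbitrarily large genus $g$ have $L=\lceil cg\rceil$ distinct rational points $P_a$. Take a multiple $m=O(L)$ of $m_0$ with $m>k(2g+L)+4g+3$. By the Weil bound there is a place $P$ of degree $m$. Take a divisor $D$ of degree $2g+L$ whose support avoids $P$ and the $P_a$.

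By Riemann--Roch, evaluation $\mathcal L(D)\to\F^L$ at the $P_a$ is onto. Composing a linear section with evaluation at $P$ gives $\phi\colon\F^L\to\F_{p^m}$. Evaluation at $P$ is injective on $\mathcal L(dD)$. So there are linear maps $\psi_a\colon\F_{p^m}\to\F$ with
\[\psi_a\big(\phi(c_1)\cdots\phi(c_d)\big)=(c_1)_a\cdots(c_d)_a.\]

Extend $\phi$ to a map $W^L\to W\otimes\F_{p^m}$. Let $\bu'$ consist of the $m$ coordinates over $\F$ of each $u\circ\phi$. For $T\in\fa$ we have $T\circ\phi\in[\bu']\otimes\F_{p^m}$ by~\eqref{eq:pd}, and $\psi_a(T\circ\phi)$ is the $a$-th copy of $T$.
\end{proof}

We next show that a subspace over $\K$ can be replaced by one over $\F$, for the purposes of interpolation. The replacement is a step of a Harder--Narasimhan filtration, as in~\cite{FW94}.

\begin{lemma}\label{lem:interp}
Let $(N_\sigma)$ be a finite family of subspaces of a $\K$-space $E$. Suppose that $\Exp_\sigma\dim(N_\sigma\cap S)\le(1-\theta)\dim S$ for every subspace $S$, and that $4\dim E\cdot2^D(1-\theta/2)^L<1$. Then there are distinct $t_1,\ldots,t_L\in\K$ and indices $\sigma_l$ such that no nonzero $v\in E[t]$ of degree at most $D$ has $v(t_l)\in N_{\sigma_l}$ for all $l$.
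\end{lemma}
\begin{proof}
We impose the conditions one at a time. Let $d_s$ be the dimension of the current space of solutions of degree at most $s$, and let $\rho_s$ be its rank over $\K(t)$. Considering leading coefficients gives $d_s-d_{s-1}\le\rho_s$. So the potential $\Psi=\sum_{s\ge0}2^{-s}d_s$ satisfies $\sum2^{-s}\rho_s\ge\Psi/2$.

For all but finitely many $t$, evaluation at $t$ has rank $\rho_s$ for every $s$. The condition $v(t)\in N_\sigma$ then lowers $d_s$ by at least $\theta\rho_s$ on average over $\sigma$. Hence some $\sigma$ multiplies $\Psi$ by at most $1-\theta/2$. Initially $\Psi=4\dim E$, so after $L$ steps $\Psi<2^{-D}$, and $d_D=0$.
\end{proof}

\begin{lemma}[rational hull]\label{lem:hull}
Let $E$ be a graded $\F$-space and $N\sub E\otimes\K$ a graded subspace. There is a graded subspace $H$, defined over $\F$, such that the following hold over $\K$ for all large $A$. In each part, the $N_l$ are suitable Galois conjugates of $N$.
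\begin{itemize}
\item[(a)] There are $O(A)$ points $t_l$ such that for all $\kappa\in H$ and $s\in\K$, there are $\kappa_l\in N_l$ with $s^c\kappa=\sum_lt_l^c\kappa_l$ for $0\le c\le kA$.
\item[(b)] There are distinct points $t_1,\ldots,t_{2kA},s_1,\ldots,s_A$ such that for all $\xi_1,\ldots,\xi_A\in H^\perp$, there is $\xi\in H^\perp[t]$ of degree below $2A$, depending linearly on them, with $\xi(s_a)=\xi_a$ and $\xi(t_l)\in N_l^\perp$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $\eta=1/(4k)$, and let $N^\sigma$ range over the finitely many conjugates of $N$. The function
\[S\mapsto\Exp_\sigma\dim(N^\sigma\cap S)-\eta\dim S\]
is supermodular on subspaces of $E\otimes\K$, so it has a largest maximizer $H$. By uniqueness, $H$ is invariant under the Galois group and under rescaling of the graded pieces. So it is graded and defined over $\F$.

(a) Comparing $H$ with its subspaces shows that the annihilators $(N^\sigma\cap H)^\perp\sub H^*$ satisfy Lemma~\ref{lem:interp} with $\theta=\eta$. Take $D=kA$ and $L=O(A)$. A polynomial $v\in H^*[t]$ of degree at most $kA$ is then determined by the restrictions of the $v(t_l)$ to $N_l\cap H$. So the functional $v\mapsto\ang{v(s),\kappa}$ has the form $\sum_l\ang{v(t_l),\kappa_l}$, which is the claim.

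(b) Comparing $H$ with the spaces containing it shows that the images $\bar N^\sigma$ in $\bar E=(E\otimes\K)/H$ satisfy Lemma~\ref{lem:interp} with $\theta=1-\eta$. Take $L=2kA$ and $D=L-A$. This is allowed for large $A$, because
\[2^D(1-\theta/2)^L=\big((1+\eta)^{2k}/2\big)^A\to0.\]
Let the $s_a$ be any further distinct points. A linear dependence among the conditions on $\xi$ is an $\bar E$-valued word of the dual Reed--Solomon code on these $L+A$ points, with entry in $\bar N_l$ at $t_l$. Up to nonzero scalars, its entries are the values of some $v\in\bar E[t]$ of degree below $L+A-2A=D$. So $v=0$, and the conditions are independent.
\end{proof}

\subsection{Dividing the generators among the copies}

A symmetric form on $U\oplus V$ of bidegree $(k-b,b)$ is determined by its restriction to $U^{k-b}\times V^b$. We use this restriction when applying Section~\ref{sec:rel}, and let $B$ be the set of $V$-slots. Passing between the two changes ranks by at most a constant factor.

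Theorem~\ref{thm:DR} is the case $V=0$ of the next proposition, with a single form: take the $a$ with the shortest list.

\begin{proposition}\label{prop:descent}
Let $(T_i)$ be a finite family of symmetric forms on $U\oplus V$ over $\F$, of bidegree $(k-b,b)$ with $b<k$. Let $\bb$ be a system over $\K$ supported in $B$. Suppose that each $T_i$ is congruent modulo $\ang\bb$ to a form of partition rank $r_i$ over $\K$, and put $M=|\bb|+\sum r_i$.

Then there are $L\ge1$, a list $\bv$ of symmetric forms on $V^L$, and lists $\bu_{i,a}$ of symmetric forms of degree below $k$ on $U\oplus V^L$, such that
\[T_i(z,x^{(a)})\in[\bv,\bu_{i,a}]\quad\text{for all $i$ and all $a\le L$}.\]
Here $z\in U$ and $x\in V^L$. All these lists are over $\F$, and their total size is $O(LM)$.
\end{proposition}
\begin{proof}
Induct on $k$. If $k=1$ then every $T_i$ is zero. Otherwise, replace $U$ by a direct sum $\bigoplus U_i$ of copies of itself, so that each $T_i$ has its own summand, and put $W=U\oplus V$.

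A bounded number of times we will \emph{copy}. This means that we replace $W$ by some $W^L$, replace the family $(T_i)$ and all attached data by their copies, and replace $M$ by $LM$. Each member of the family still has its own summand of $U$. We claim that, after copying,
\begin{equation}\label{eq:goal}
T_i\in[\bv,\Lambda,\bu_i].
\end{equation}
Here $\bv$ consists of forms on $V$, $\Lambda$ is a subspace of $U^*$, and $\bu_i$ consists of forms of degree below $k$ on $W$. All are over $\F$, with $|\bv|+\dim\Lambda+\sum|\bu_i|=O(M)$.

The claim implies the proposition. Indeed, the spaces $\Lambda_i=\Lambda\cap U_i^*$ have total dimension at most $\dim\Lambda$. A complement of $\Lambda_i$ in $\Lambda$ meets $U_i^*$ trivially, so some retraction $U^*\to U_i^*$ maps $\Lambda$ into $\Lambda_i$. The induced map on forms fixes $T_i$ and $\bv$. Apply it to~\eqref{eq:goal}, and add a basis of $\Lambda_i$ to the image of $\bu_i$.

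To prove the claim, note that the span of the $T_i$ has $\PR=O(M)$ over $\K$. By Proposition~\ref{prop:closed} and Lemma~\ref{lem:curve}, after copying it lies in an ideal $[\cdot]$ with $O(M)$ \emph{shared} generators over $\F$, of degree below $k$. We always split shared generators into bihomogeneous components and sort them. Forms on $V$ go to $\bv$, linear forms on $U$ go to $\Lambda$, and the rest span a space $E$. So the generators in $E$ have degree at least $2$ and involve $U$.

Start with empty lists $\bu_i$. Suppose that, after subtracting an element of $[\bu_i]$, each $T_i$ leaves a remainder $T_i'$ of the same bidegree. Suppose also that $T_i'$ is, modulo $[\bv,\Lambda]$, the value of an expression in $E$ with monomials of level $\tau=(m,\omega)$ or deeper. We show how to remove level $\tau$ while keeping the total size $O(M)$. After the last level we have~\eqref{eq:goal}.

Let $X_i\in\Gamma(E^*)\otimes\Gamma(W)$ be the part of level $\tau$. It is a symmetric form on $E^*\oplus W$ of bidegree $(m,k-\omega)$. Since $\omega\ge2m$, \emph{its degree is below $k$}.

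\medskip\noindent\emph{Step 1: $X_i$ has low rank on a subspace over $\K$.}
Modulo $\ang\bb$, the form $T_i'$ is a sum of $r_i'=O(r_i+|\bu_i|)$ products. Restrict the $U$-slots to the kernel of $\Lambda$. Apply Lemma~\ref{lem:lead} to the system consisting of $\bb$, the placements of $\bv$ and of a basis of $E$, and both factors of all these products. It has size $O(M)$.

Let $N\sub E\otimes\K$ be spanned by the bihomogeneous generators having some placement whose restriction lies in the corresponding $D_I$. Each graded piece of $N$ has $\PR=O(M)$, as witnessed by $\Lambda$ and by extensions of the members of $\bg'$.

Split each $E^*$-slot of $X_i$ by bidegree, and each $W$-slot into $U$ and $V$. Each nonzero piece is, up to relabeling slots, one of the tensors $(X_i)_\pi$. So the lemma gives a system $\bb'$ of size $O(M)$ on the $W$-slots such that
\begin{equation}\label{eq:low}
\text{on $(N^\perp)^m\times W^{k-\omega}$, the form $X_i$ is a sum of $O(r_i')$ products modulo $\ang{\bb'}$.}
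\end{equation}
Since $X_i$ is defined over $\F$, every Galois conjugate of~\eqref{eq:low} holds too.

\medskip\noindent\emph{Step 2: passing to a subspace over $\F$.}
Take $H$ and a large $A$ from Lemma~\ref{lem:hull}, and use the points in~(b). In each $E^*$-slot substitute the polynomial $\xi(t)$ given there. In each $W$-slot substitute the polynomial $y(t)$ of degree below $A$ with $y(s_a)=y^{(a)}$, where $y\in W^A$.

Then $X_i(\xi(t),y(t))$ has degree below $2kA$ in $t$. So its value $X_i(\xi_a,y^{(a)})$ at $s_a$ is a linear combination of its values at the $t_l$, and a conjugate of~\eqref{eq:low} applies to each of those. Use separate variables $\xi_{i,a}$ for each $i$. Then the forms $X_i(\xi_{i,a},y^{(a)})$ satisfy the hypothesis of Lemma~\ref{lem:sep}, with a system of size $O(AM)$.

By that lemma, these forms on $H^\perp\oplus W^A$ satisfy the hypothesis of the proposition, in lower degree and with parameter $O(AM)$. Apply the induction hypothesis and copy accordingly. We obtain
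\[X_i|_{H^\perp\oplus W}\in[\bv',\bu_i'],\]
where $\bv'$ consists of forms on $W$, the members of $\bu_i'$ have lower degree than $X_i$, and the total size is $O(M)$.

Choose a graded complement of $H$ in $E$, and identify it with the dual of $H^\perp$. Split $\bv'$ and $\bu_i'$ into multihomogeneous components. Then $X_i$ is a sum of three expressions of level $\tau$ and of the same total bidegree:
\begin{itemize}
\item an element of $[\bu_i']$;
\item monomials with coefficients in $[\bv']$;
\item monomials with a generator in $H$.
\end{itemize}
Here $H$ is taken on the copy to which $X_i$ belongs. Every member of $\bu'_i$ that is used has multidegree strictly below that of a monomial of $X_i$, so its value has degree below $k$. Add these values to $\bu_i$, and subtract the value of the first expression from $T_i'$. Add $\bv'$ to the shared generators, so that Lemma~\ref{lem:push} handles the second.

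\medskip\noindent\emph{Step 3: the generators in $H$.}
Return to the moment when the $A$ copies were made. Let $\kappa\in H$ be homogeneous. Lemma~\ref{lem:hull}(a), with $s=s_a$, gives
\[\kappa(y^{(a)})=\sum_l\kappa_l(y(t_l)),\]
where we may take $\kappa_l\in N_l$ of the same bidegree. So the $A$ copies of each graded piece of $H$ span a space with $\PR=O(AM)$ over $\K$. After copying, this bound reads $O(M)$.

Apply Proposition~\ref{prop:closed} and Lemma~\ref{lem:curve} to each graded piece, copying again. All copies of that piece then lie in an ideal $[\cdot]$ with $O(M)$ generators over $\F$ of lower degree. Add these to the shared generators. Lemma~\ref{lem:push} now handles the third expression, and level $\tau$ is removed.
\end{proof}

\section{Proof of Theorem~\ref{thm:rank}}\label{sec:final}

By Section~\ref{sec:lower} we may assume $p\le k$. We may also assume $\bar f\ne0$, so that $r=\AR(\bar f)=\Omega(1)$.

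\subsection{Polynomials from characters}

Let $\zeta=e(1/p)$ and $\mathcal O=\mathbb{Z}_{(p)}[\zeta]$. This is a discrete valuation ring with uniformizer $\varpi=\zeta-1$ and residue field $\F$. Its valuation $\nu$ satisfies $\nu(p)=p-1$, and $\nu(t!)\le t-1$ for $t\ge1$.

Let $S$ be the ring of functions $a(x)=\sum_\xi a_\xi\zeta^{\xi(x)}$ with $a_\xi\in\mathcal O$, where $\xi$ ranges over the linear forms on $\F^n$. Put
\[T_j(a)=\sum_\xi(a_\xi\bmod\varpi)\,\xi^{\otimes j}\in\Gamma(\F^n).\]
Since $\zeta^c-1\equiv c\varpi\pmod{\varpi^2}$, we have $\Delta^ja\equiv\varpi^jT_j(a)\pmod{\varpi^{j+1}}$. This has two consequences.
\begin{itemize}
\item The function $a\bmod\varpi^k$ is determined by at most $k$ polynomials of degree below $k$, obtained by composing it with characters of the group $\mathcal O/\varpi^k$.
\item Fix an additive map $\lambda\colon\mathcal O/\varpi^{k+1}\to\RZ$ with $\lambda(\varpi^k)=1/p$. Then $\lambda\circ a$ has degree at most $k$ and polarization $T_k(a)$.
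\end{itemize}

\begin{lemma}\label{lem:span}
We have $\bar f=T_k(a)$ for some $a\in S$ with $a(0)=0$.
\end{lemma}
\begin{proof}
From $(1+\Delta_x)^p=1$ we get $\Delta_x^p=-p\Delta_xq(\Delta_x)$, where $q\in\mathbb{Z}[t]$ and $q(0)=1$. Hence $\Delta_x^p\Delta_yq(\Delta_y)=\Delta_x\Delta_y^pq(\Delta_x)$. So $\bar f$, viewed as a functional on $\mathrm{Sym}^k(\F^n)$, kills all multiples of the elements $x^py-xy^p$. These generate the ideal of homogeneous polynomials vanishing at every $\xi$. Thus $\bar f$ is a combination of the evaluations $\xi^{\otimes k}$. Subtracting a constant from $a$ does not change $T_k(a)$.
\end{proof}

Let $x_1,\ldots,x_n$ now denote coordinates on $\F^n$, and put $u_i=\zeta^{x_i}-1$. Then $S/\varpi S=\F[u_1,\ldots,u_n]/(u_i^p)$; let $\fm$ be its maximal ideal. We say that $a\in S$ has \emph{order} $j$ if its reduction lies in $\fm^j$. The map $\sum_jT_j$ is multiplicative and sends $u_i$ to $x_i$ plus higher terms. So $T_j$ kills $\fm^{j+1}$, and it identifies $\fm^j/\fm^{j+1}$ with the degree-$j$ part of
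\[\Gamma_0=\F[x_1,\ldots,x_n]/(x_i^p)\sub\Gamma(\F^n).\]

\begin{lemma}[lifting]\label{lem:lift}
Let $T\in\Gamma_0$ have degree $j$, with $2\le j\le k$. Then $T=T_j(b)$ for some $b\in S$ of order $j$ such that $b\bmod\varpi^{k+1}$ is a function of $O(\DR(T))$ polynomials of degree below $k$.
\end{lemma}
\begin{proof}
Write $T$ as a sum of $O(\DR(T))$ terms $\gamma_m(g)h$ with $\deg g<j$. We may take the linear generators to be independent, and choose coordinates that include them. Apply the ring projection $\Gamma(\F^n)\to\Gamma_0$ that kills $\gamma_m(x_i)$ for $m\ge p$. Its kernel is closed under divided powers.

Suppose $g\in\Gamma_0$ has degree at least $2$, and write $g=\sum_s\mu_s$ as a sum of scalar multiples of monomials. By~\eqref{eq:pd} we have $\gamma_t(\mu_s)=0$ for $t\ge p$, so
\begin{equation}\label{eq:gamma}
\gamma_m(g)=\sum_{\sum m_s=m,\ m_s<p}\ \prod_s\mu_s^{m_s}/m_s!\ \in\Gamma_0.
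\end{equation}
Hence we may assume that each term of $T$ has one of two shapes. It is either $gh$ with $g,h\in\Gamma_0$ of positive degree, or a scalar multiple of $\gamma_m(g)$ with $m\ge2$, $g\in\Gamma_0$ and $\deg g\ge2$.

Let $\tilde g\in S$ be obtained from $g$ by lifting its coefficients and replacing $x_i$ with $u_i$. Its values lie in $\varpi\mathcal O$. Lift $gh$ to $\tilde g\tilde h$. Modulo $\varpi^{k+1}$, this is determined by $\tilde g$ and $\tilde h$ modulo $\varpi^k$.

Lift $\gamma_m(g)$ to $\tilde g^m/m!$. From $(1+u_i)^p=1$ we get $u_i^p\in pu_iS$. Hence $u_i^t\in p^{\lfloor(t-1)/(p-1)\rfloor}S\sub t!\,S$ for $t\ge1$. Each $\tilde\mu_s$ is divisible by a product $u_iu_l$, so $\tilde\mu_s^t/t!\in pS$ for $t\ge p$. By the multinomial theorem and~\eqref{eq:gamma}, $\tilde g^m/m!$ lies in $S$, has order $j$, and is mapped by $T_j$ to $\gamma_m(g)$.

Finally, let $\nu(y)\ge1$ and $\nu(\delta)\ge k$. Then
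\[\frac{(y+\delta)^m-y^m}{m!}=\sum_{t=1}^m\frac{y^{m-t}}{(m-t)!}\cdot\frac{\delta^t}{t!}\equiv0\pmod{\varpi^{k+1}}.\]
Indeed, $\nu(\delta^t/t!)\ge t(k-1)+1$, which exceeds $k$ for $t\ge2$. For $t=1$ the other factor has positive valuation, since $m\ge2$. So $\tilde g^m/m!$ modulo $\varpi^{k+1}$ is determined by $\tilde g$ modulo $\varpi^k$.
\end{proof}

\subsection{Main proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
We show, for $j=1,\ldots,k+1$, that $\bar f=T_k(a)+T_k(b)$, where $a$ has order $j$ and $b\bmod\varpi^{k+1}$ is a function of $O(r)$ polynomials of degree below $k$. For $j=1$ this is Lemma~\ref{lem:span}, with $b=0$. Suppose it holds for some $j\le k$. There are three cases.

If $j\not\equiv k\pmod{p-1}$, replace $a(x)$ by $-\sum_{c=1}^{p-1}c^{-k}a(cx)$. This preserves $T_k(a)$ and the order, and makes $T_j(a)=0$. So the new $a$ has order $j+1$.

If $j=1$, put $\xi=T_1(a)$ and move $\zeta^{\xi}-1$ from $a$ to $b$. This is a function of one linear form.

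In the remaining case $j\ge2$ and $j\equiv k\pmod{p-1}$. By Fermat's little theorem,
\[T_j(a)(v_1,\ldots,v_j)=T_k(a)(v_1,\ldots,v_1,v_2,\ldots,v_j).\]
Applying~\eqref{eq:fourier} to $\lambda\circ b$ gives $\AR(T_k(b))=O(r)$. By subadditivity and Theorem~\ref{thm:CY}, $\PR(T_k(a))=O(r)$. In each product of a decomposition, take the factor that avoids the last slot. These factors become $O(r)$ homogeneous polynomials of degree below $k$ in $v_1,\ldots,v_{j-1}$. By Warning's second theorem~\cite{War35}, polynomials of total degree $D$ with a common zero vanish together with probability at least $p^{-D}$. Hence $\AR(T_j(a))=O(r)$.

Theorems~\ref{thm:CY} and~\ref{thm:DR} now give $\DR(T_j(a))=O(r)$. Move the lift provided by Lemma~\ref{lem:lift} from $a$ to $b$. The new $a$ has order $j+1$.

At $j=k+1$ we have $\bar f=T_k(b)$. So $Q_0=f-\lambda\circ b$ has degree below $k$, and $\lambda\circ b$ is a function of $O(r)$ polynomials of degree below $k$.
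\end{proof}

\end{document}
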